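\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\A}{\mathcal A}
\newcommand{\Oo}{\mathcal O}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Qd}{Qd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[The rank conjecture in large rank]{The rank conjecture for free actions on products of spheres fails in arbitrarily large rank}
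\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Benson and Carlson conjectured that every finite group of rank $r$ acts freely on a finite complex homotopy equivalent to a product of $r$ spheres. We give counterexamples in every even rank $r\geq4$ not divisible by $12$. They are groups $\PSL_3(q^m)\times\PSL_3(p^m)$, with $r=2m$. The fusion at $q$ forces the dimensions of the two smallest spheres to be exponentially far apart, and the fusion at $p$ forbids so large a gap.
\end{abstract}

\maketitle

\section{Introduction}

The rank $\rk(G)$ of a finite group $G$ is the largest $r$ such that $G$ contains $(\Z/p)^r$ for some prime $p$. Let $h(G)$ be the least $k$ such that $G$ acts freely on a finite complex homotopy equivalent to a product of $k$ spheres. Swan \cite{Sw} proved that $h(G)=1$ in rank one, and Benson and Carlson \cite{BC} conjectured that always $h(G)=\rk(G)$. The inequality $h\geq\rk$ is a question about elementary abelian groups. It has recently been settled at the prime $2$ by VandeBogert \cite{Va}, and at primes large compared with the dimension it follows from work of Hanke \cite{Han}. The opposite inequality asks for actions, and constructing them depends on $p$-fusion. This is one of the motivations for the classification of rank two fusion systems by D\'iaz, Ruiz and Viruel \cite{DRV}.

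Such actions are known for $p$-groups of rank two \cite{AS}, for rank two groups that do not involve $\Qd(p)=(\Z/p)^2\rtimes\SL_2(p)$ for any odd $p$ \cite{Ja}, and for $p$-groups of rank three with $p$ odd \cite{Kl}. All of them are built as towers of spherical fibrations. For $\Qd(p)$ the first stage of such a tower does not exist \cite{Un,OY}. That excludes a construction, not an action, and the conjecture has remained open; see \cite{RSY}, and \cite{HY} for a survey. We show that it fails, and that it cannot be rescued by assuming the rank to be large.

\begin{theorem}\label{main}
Let $r=2m\geq4$ be an even integer not divisible by $12$. There are a prime $q$ and infinitely many primes $p$ such that
$$G=\PSL_3(q^m)\times\PSL_3(p^m)$$
has rank $r$, but does not act freely on any finite-dimensional complex with the integral cohomology ring of a product of $r$ spheres. In particular $h(G)>\rk(G)$.
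\end{theorem}

\begin{proof}
Choose a prime $q>3r+1$ with $q\geq p_0(r)$, the bound of Theorem \ref{koszul}. Take $q\equiv2\bmod3$ if $m$ is odd, and $q\equiv1\bmod3$ if $m$ is even. Let $V=\F_{q^m}^2=\F_{q^r}$ be the unipotent radical of a maximal parabolic subgroup of $\PSL_3(q^m)$. The Levi element given by $A\in\GL_2(q^m)$ acts on $V$ as $A\det A$. So a Singer cycle gives a subgroup $V\rtimes W$, where $W$ is the group of $(q^m+2)$-th powers in $\F_{q^r}^\times$. If $m$ is odd, then $W=\F_{q^r}^\times$. If $m$ is even, then $W$ is the group of cubes and $(q^r-1)/(q-1)\equiv r\not\equiv0\bmod3$. In both cases $W\F_q^\times=\F_{q^r}^\times$ and $|W\cap\F_q^\times|>r$. Let $K$ and $c>0$ be the constants of Theorem \ref{gap}.

Let $p$ be a large prime which is $1$ modulo $3K$ and a primitive root modulo $q$. Then neither factor of $G$ has order divisible by the characteristic of the other. Each factor has rank $r$ at its own characteristic and rank at most $2$ at every other prime. Hence $\rk(G)=r$.

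Suppose that $G$ acts freely on a complex as in the statement. The action on cohomology is trivial, since $G$ is generated by elements of orders $p$ and $q$. By Theorem \ref{koszul} the spheres have odd dimensions $2a_i-1$, with $a_1\leq\dots\leq a_r$. By Theorem \ref{upper}, $(p-1)/3$ divides every $a_i$, so Theorem \ref{gap} applies. Together the two theorems give
$$c\,a_1\leq\log a_2\leq\log(2a_1+1)+(4a_1/p+4)\log p,\qquad a_1\geq(p-1)/3.$$
This is impossible for large $p$. Finally, an action on fewer than $r$ spheres would give one on $r$ spheres, by adding factors with trivial action.
\end{proof}

A counterexample in one rank does not formally yield one in a higher rank, because the additional spheres can be used to avoid the obstruction. The proof therefore has to control all $r$ spheres at once. It does so through three results.

\begin{itemize}
\item Theorem \ref{koszul} determines the cohomology of the orbit space when $(\Z/p)^r$ acts freely on $r$ spheres and $p$ is large compared with $r$. There is no condition on the dimensions.
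\item Theorem \ref{gap} gives an exponential gap between the two smallest dimensions, in every rank $r\geq2$. The earlier restrictions on dimensions of Oliver \cite{Ol} and of R\"uping, Stephan and Yal\c c\i n \cite{RSY} concern $A_4$ and use Steenrod operations. Here these give only a linear gap. The exponential one comes from the action of the Morava stabilizer group on Lubin--Tate space.
\item Theorem \ref{upper} is a quantitative form of the obstruction of \"Unl\"u \cite{Un} and of Okay and Yal\c c\i n \cite{OY}. It bounds the skeleton over which the forbidden spherical fibration can exist.
\end{itemize}

We make no claim about the remaining ranks, and we do not determine $h(G)$ for the groups above.

\medskip
\noindent{\bf Organization of the paper:} Section \ref{s:large} states Theorem \ref{koszul} and its first consequences. Sections \ref{s:linear} and \ref{s:exp} treat the prime $q$, and Section \ref{s:fixed} treats the prime $p$. The Appendix contains the proof of Theorem \ref{koszul}.

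\medskip
\noindent{\bf Notation:} An \emph{$r$-sphere product} is a finite-dimensional CW-complex with the integral cohomology ring of $S^{n_1}\times\dots\times S^{n_r}$, where $1\leq n_1\leq\dots\leq n_r$. Actions are cellular. Cohomology has coefficients in the prime field unless stated otherwise. For $V$ elementary abelian of odd order and rank $r$, we write $H^*(V)=R\otimes\Lambda(u_1,\dots,u_r)$, where $R$ is the polynomial ring on the Bocksteins $y_i=\beta u_i$. The \emph{polynomial part} of a class is its image in $R$ modulo the $u_i$. Degrees of elements of $R$ are polynomial degrees, that is, half the cohomological ones.

\section{Free actions at large primes}\label{s:large}

An element of prime order $p>2^r+1$ acts trivially on the cohomology of an $r$-sphere product, because a nontrivial integral representation of $\Z/p$ has rank at least $p-1$.

\begin{theorem}\label{koszul}
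For every $r$ there is a number $p_0(r)>2^r+1$ with the following property. Let $p\geq p_0(r)$ be prime, and let $V=(\Z/p)^r$ act freely on an $r$-sphere product $X$. Then every $n_i$ is odd, say $n_i=2a_i-1$, and the classifying map induces an isomorphism
$$H^*(X/V)\cong H^*(V)/(f_1,\dots,f_r),\qquad f_i\in H^{2a_i}(V).$$
The polynomial parts of the $f_i$ form a regular sequence in $R$.
\end{theorem}

\begin{corollary}\label{sparse}
Suppose moreover that the action extends to a cohomologically trivial action of $V\rtimes W$, where $W\leq\Aut(V)$ has order prime to $p$ and contains a group of scalars of order $e>r$. Then:
\begin{enumerate}[\rm(a)]
\item $H^*(V)^W$ vanishes in degrees $\equiv1\bmod2e$, and lies in $R$ in degrees $\equiv0\bmod2e$.
\item $e$ divides every $a_i$, and the $f_i$ can be chosen in $R^W$. They then generate an ideal of $R$ closed under the Steenrod operations.
\end{enumerate}
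\end{corollary}

\begin{proof}
A nonzero scalar-invariant element of $R_i\otimes\Lambda^j$ has $i+j\equiv0\bmod e$. So its cohomological degree is $\equiv-j\bmod2e$, with $0\leq j\leq r$. This gives (a).

Let $I=(f_1,\dots,f_r)$. The $E_2$-term $\Tor^{H^*(V)}(H^*(V)/I,\F_p)$ of the Eilenberg--Moore spectral sequence for $H^*(X)$ has dimension $2^r$, so the spectral sequence collapses. Thus $W$ acts trivially on $\Tor_1=I/H^{>0}(V)I$, and by averaging we may take the $f_i$ invariant. Their polynomial parts are nonzero, so $e\mid a_i$, and then $f_i\in R$ by (a). The ideal $I$ is Steenrod closed because it is the kernel of a map of spaces.
\end{proof}

We also need the following consequence of Serre's description of the Steenrod closed prime ideals of $R$ \cite{Se}.

\begin{lemma}\label{serre}
If $\varphi\in R$ is homogeneous and nonzero, and $P^i\varphi\in(\varphi)$ for all $i$, then $\varphi$ is a product of linear forms over the prime field.
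\end{lemma}

\section{A linear gap}\label{s:linear}

In this section and the next, $r\geq2$, $q$ is an odd prime, $V=\F_{q^r}$, and $W\leq\F_{q^r}^\times$ satisfies $W\F_q^\times=\F_{q^r}^\times$. We regard $R$ as a ring of functions on $V\otimes\overline\F_q$. The zero sets of the $\F_q$-linear forms are the \emph{rational hyperplanes}. There are $N=(q^r-1)/(q-1)$ of them, and $W$ permutes them transitively. The product $L$ of their equations is, up to a scalar, the Moore determinant $\det(y_i^{q^t})_{1\leq i\leq r,\,0\leq t<r}$.

\begin{proposition}\label{linear}
Let $f_1,\dots,f_r\in R^W$ be a regular sequence, of degrees $a_1\leq\dots\leq a_r$, generating a Steenrod closed ideal. Suppose that every $a_i$ is divisible by $(q^r-1)\ell$, where $\ell>6rNq$ is prime. Then $a_2-a_1\geq a_1/2r$.
\end{proposition}

The proof turns the Steenrod action into descent data along a power of Frobenius, and computes their exponents in the sense of Gieseker \cite{Gi}.

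\begin{proof}
Let $j$ be least such that $j=r$ or $a_{j+1}-a_j\geq a_1/2r$. Then $a_j<3a_1/2$. Suppose that $j\geq2$, and write $f$ for the column $(f_1,\dots,f_j)$. Let $Q$ be the largest power of $q$ with $4rNQ\leq a_1$. Then $a_j<6rNqQ$. We show that $Q$ divides one of $a_1,\dots,a_j$. This contradicts the divisibility by $\ell$.

\emph{Step 1: a cocycle.} Substitute $y_i\mapsto y_i+\sum_{t<r}\xi_ty_i^{q^t}$ in $f$, and compute modulo $(\xi_0^Q,\dots,\xi_{r-1}^Q)$. The coefficient of each monomial in the $\xi_t$ lies in the ideal, since the ideal is homogeneous and Steenrod closed. It has degree at most $a_j+NQ$, so it lies in $(f_1,\dots,f_j)$. The substitution therefore multiplies $f$ by a matrix over $R[\xi]/(\xi_t^Q)$.

After inverting $L$ we can solve the equations $\sum_t\xi_ty_i^{q^t}=\eta_i$ for the $\xi_t$. We obtain a matrix $M(y,\eta)$ over $R[1/L][\eta]/(\eta_i^Q)$ such that
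$$f(y+\eta)=M(y,\eta)f(y).$$
Its denominators divide $L^{rQ}$, and its entry $(i,k)$ is homogeneous of degree $a_i-a_k$. The $f_i$ have no syzygy of degree less than $2a_1$, while $a_j+2rNQ<2a_1$. So $M$ is the only homogeneous solution of this equation whose denominators divide $L^{2rQ}$. Since $L(y+\eta)^Q=L(y)^Q$, it follows that $M$ is $W$-invariant and that
\begin{equation}\label{cocycle}
M(y,0)=1,\qquad M(y,\eta+\eta')=M(y+\eta,\eta')\,M(y,\eta).
\end{equation}
It also follows that the scaling $y\mapsto\theta y$, where $(\theta-1)^Q=0$, has matrix $\operatorname{diag}(\theta^{a_i})$.

\emph{Step 2: residues.} Let $w$ lie on exactly one rational hyperplane $\lambda=0$. Let $\Oo$ be the local ring at $w$ of a smooth subvariety transverse to this hyperplane. Consider a displacement $\eta$ with entries in $\eps\Oo[\eps]/(\eps^Q)$ such that $\lambda(\eta)=\kappa\lambda(y)$ for some $\kappa\in\eps\Oo[\eps]/(\eps^Q)$. Take $\lambda$ as the first coordinate, and divide the first equation for the $\xi_t$ by $\lambda$. The determinant of the system becomes $L/\lambda$, which is a unit at $w$. Thus $M(y,\eta)$ is regular at $w$. If $\eta$ vanishes at $w$, then the value of $M(y,\eta)$ there depends only on $w$ and $\kappa(w)$. We call it $\Res_w(\eps)$ when $\kappa(w)=\eps$.

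Apply \eqref{cocycle} to the displacements that multiply $\lambda$ by $1+\eps$ and fix the other coordinates. This shows that $\Res_w$ is a representation of the group scheme $\mu_Q$, depending algebraically on $w$. So the multiplicities of its characters do not depend on $w$. It fixes the vector $f(w)$, which is nonzero for general $w$ because $j\geq2$. Hence \emph{the trivial character occurs in every $\Res_w$.}

\emph{Step 3: an invariant plane.} Over $\overline\F_q$ there are coordinates $z_1,\dots,z_r$ in which $\alpha\in W$ multiplies $z_i$ by $\alpha^{q^{i-1}}$, and the rational forms are the $\sum_i\beta^{q^{i-1}}z_i$ with $\beta\in\F_{q^r}$. The rational hyperplanes meet the plane $z_3=\dots=z_r=0$ in $N$ distinct lines. On this plane $L$ is a nonzero multiple of $Z_1-Z_2$, where $Z_1=z_1^N$ and $Z_2=(-z_2)^N$. Restrict $y$ and $\eta$ to the plane. Every element of $\mu_N\times\mu_N$ acts on it as an element of $W$ times a scalar from $\F_{q^r}^\times$. Since $q^r-1$ divides the $a_i$, the matrix $M$ is invariant under $\mu_N\times\mu_N$.

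By \eqref{cocycle}, $M$ is a descent datum along the $Q$-th power Frobenius on the locus $L\neq0$ in the plane. So for each $(\mu_N\times\mu_N)$-orbit in this locus there is a matrix $g$ with $g(z+\eta)=M(z,\eta)g(z)$ which is the identity at the points of the orbit. After averaging, $g$ is invariant, and so it is a function of $(Z_1,Z_2)$.

Let $A(\eps)$ be the value of $M$ on the displacement $(Z_1,Z_2)\mapsto(Z_1+\eps,Z_2+\eps)$, where $\eps^Q=0$. It is defined where $LZ_1Z_2\neq0$. The formula $A(\eps)=g(Z_1+\eps,Z_2+\eps)g(Z_1,Z_2)^{-1}$ shows that it is regular wherever $L\neq0$. The displacement preserves $L$, so by Step 2 it is also regular along $L=0$ away from the origin. Hence the entries of $A(\eps)$ are polynomials in $Z_1,Z_2,\eps$. The entry $(i,k)$ is homogeneous of degree $(a_i-a_k)/N$, and $A(0)=1$. Therefore $A(\eps)$ is lower triangular with diagonal entries $1$.

\emph{Step 4.} Consider the displacement that fixes $Z_2$ and multiplies $Z_1-Z_2$ by $1+\eps$. It is the scaling of $(Z_1,Z_2)$ by $1+\eps$, followed by a translation as in Step 3. By \eqref{cocycle} its matrix is triangular, with diagonal entries $(1+\eps)^{a_i/N}$. At a nonzero point $w$ of the plane with $L(w)=0$, this matrix is $\Res_w(\eps)$. By Step 2, $(1+\eps)^{a_i/N}=1$ for some $i\leq j$. So $Q$ divides $a_i$.
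\end{proof}

\section{An exponential gap}\label{s:exp}

We keep the notation of Section \ref{s:linear}. We assume in addition that $q\geq p_0(r)$ and that $e=|W\cap\F_q^\times|>r$. Let $V\rtimes W$ act freely and cohomologically trivially on an $r$-sphere product $X$, and choose the $f_i\in R^W$ as in Corollary \ref{sparse}. All constants in this section depend only on $q$ and $r$.

Let $E$ be the Morava $E$-theory of the Honda formal group of height $r$ over $\F_{q^r}$. Let $\Gamma$ be the automorphism group of this formal group, the group of units of the maximal order in a central division algebra of degree $r$ over $\mathbb Q_q$. It acts on $E$ by multiplicative operations. We have $E^0(BV)=E^0[[y_1,\dots,y_r]]/([q](y_i))$, where $y_i$ now also denotes an Euler class. We use two standard facts.

\begin{enumerate}[\rm(i)]
\item (\cite{Dr,St}) The ring $D$ of Drinfeld level $q$ structures is a quotient of $E^0(BV)$, on which $\Gamma\times\Aut(V)$ acts continuously. It is a complete regular local ring with parameters $y_1,\dots,y_r$. It is finite flat over $E^0$, and \'etale over it after inverting $q$. In $D$, the element $q$ is a unit times the product of the Euler classes of the nontrivial characters of $V$.
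\item (\cite[\S23]{GH}) There is a $\Gamma$-equivariant \'etale map from the rigid generic fibre of $\operatorname{Spf}E^0$ to $\mathbb P^{r-1}$. Here $\Gamma$ acts on $\mathbb P^{r-1}$ through a splitting of the division algebra.
\end{enumerate}

\begin{lemma}\label{lift}
There are $W$-invariant elements $F_i\in D$ such that $F_i\equiv f_i(y)$ modulo $(y)^{a_i+1}$ and, for every $\gamma\in\Gamma$,
$$\gamma F_i=\sum_k\rho_{ik}F_k,\qquad\rho_{ik}\in(y)^{\max(0,\,a_i-a_k)}.$$
\end{lemma}

\begin{proof}
Let $\mathrm{Th}$ be the cofibre of $X/(V\rtimes W)\to B(V\rtimes W)$. Its reduced mod $q$ cohomology is the $W$-invariant part of the ideal $(f_1,\dots,f_r)H^*(V)$. By Corollary \ref{sparse} it vanishes in degrees $\equiv1\bmod2e$, and in degrees $\equiv0\bmod2e$ it is generated over $R^W$ by the $f_i$. By Nakayama's lemma the same holds with coefficients in $\Z_{(q)}$, for integral lifts of the $f_i$.

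Let $E'$ be the summand of $E$ fixed by the central subgroup $\mu_e\leq\Gamma$. The group $\Gamma$ acts on $E'$, and the coefficients of $E'$ are copies of $E^0$ in the degrees divisible by $2e$. So the Atiyah--Hirzebruch spectral sequence for $\widetilde E'^*(\mathrm{Th})$ vanishes in total degree $1$, and every class of total degree $0$ is a permanent cycle. Choose $U_i\in\widetilde E'^0(\mathrm{Th})$ of skeletal filtration $2a_i$ with leading term $f_i$.

Averaging over $W\times\mu_e$ lifts each element of $R^W$ of degree $n$ to an element of $E'^0(B(V\rtimes W))$ lying in $(y)^n$. By successive approximation, every class of filtration at least $2n$ has the form $\sum_k\rho_kU_k$, with $\rho_k\in(y)^{\max(0,n-a_k)}$. This applies to $\gamma U_i$, with $n=a_i$. Let $F_i$ be the image of $U_i$ in $D$. The same approximation on $B(V\rtimes W)$ gives the congruence for $F_i$.
\end{proof}

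We now pass to an affinoid piece of the generic fibre of $D$. The Euler classes of proportional characters differ by units. So by (i) and Hensel's lemma there is an element $\varpi\in D$ which is a unit times the product of $N$ Euler classes, one for each rational hyperplane, and such that $\varpi^{q-1}$ is $q$ times a root of unity. Let $\Oo_0$ be the discrete valuation ring generated by $\varpi$ over the Witt vectors of $\F_{q^r}$. Comparing dimensions gives
$$D=\Oo_0[[y]]/(\Lambda(y)-\varpi).$$
Here $\Lambda\in(y)^N$, and its part of degree $N$ reduces to a nonzero multiple of $L$.

Let $\Oo$ be obtained from $\Oo_0$ by adjoining the $2N(q-1)$-th roots of unity and an element $\pi$ with $\pi^{2N}=\varpi$. Let $\Bbbk$ be its residue field. Using restricted power series, put
$$\A=\Oo\langle Y_1,\dots,Y_r\rangle/(\Psi),\qquad\Psi=\pi^{-N}\big(\Lambda(\pi Y)-\varpi\big).$$
Then $\A$ is flat over $\Oo$, and $\A/\pi=\Bbbk[Y]/(L)$. The map $D\to\A$ given by $y\mapsto\pi Y$ identifies $\A[1/\pi]$ with an affinoid domain in the generic fibre of $D\otimes_{\Oo_0}\Oo$. In particular $\A[1/\pi]$ is smooth, by (i).

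An element of $W$ multiplies $\varpi$ by a $(q-1)$-th root of unity. So it extends to an automorphism of $\A$ that multiplies $\pi$ by a root of unity. These automorphisms permute the components of $\A/\pi$ transitively. By continuity there is an open subgroup $\Gamma_0\leq\Gamma$ that fixes $\varpi$ and acts $\Oo$-linearly on $\A$, with $(\gamma-1)\A\subseteq q^2\A$ for all $\gamma\in\Gamma_0$.

\begin{lemma}\label{derivations}
There is a constant $C_1$ with the following property. Let $\mathfrak a\subseteq\A$ be a $\Gamma_0$-stable ideal containing $\pi^T$, where $T\geq1$. Then $q^{C_1+\lfloor\log_qT\rfloor}\delta$ preserves $\mathfrak a$ for every continuous $\Oo$-linear derivation $\delta$ of $\A$.
\end{lemma}

\begin{proof}
For $\gamma\in\Gamma_0$ the series $\log\gamma=\sum_n(-1)^{n-1}(\gamma-1)^n/n$ converges to a derivation of $\A$. The terms with $n\geq T$ have image in $\pi^T\A$. The other terms preserve $\mathfrak a$ after multiplication by $q^{\lfloor\log_qT\rfloor}$.

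The derivation $\log\gamma$ is the limit of $(\gamma^{q^n}-1)/q^n$. So under the \'etale maps of (i) and (ii), it is the pullback of the linear vector field on $\mathbb P^{r-1}$ given by the logarithm of $\gamma$ in the division algebra. These logarithms span the matrix algebra after extension of scalars. Hence the derivations $\log\gamma$ span the tangent space at every point of $\A[1/\pi]$. The module of derivations of $\A$ is finitely generated, so its quotient by their $\A$-span is killed by some $q^{C_1}$.
\end{proof}

The next lemma is the source of the exponential. It rests on the fact that a commutator has trace zero.

\begin{lemma}\label{trace}
There is a constant $C$ with the following property. Let $1\leq t<r$, and let $\Phi_1,\dots,\Phi_t\in\A$ have reductions represented by polynomials of degree at most $B$, where $B\geq2$. Suppose that the common zero set of $L$ and these polynomials has a component of dimension $r-1-t$. If $\mathfrak a=(\Phi_1,\dots,\Phi_t,\pi^T)$ is $\Gamma_0$-stable, then $T\leq C\log B$.
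\end{lemma}

\begin{proof}
Let $\mathfrak p$ be the generic point of that component. Renumber the variables so that $s=(Y_{t+2},\dots,Y_r)$ is a transcendence basis of its residue field. Let $\Oo_1$ be the completion of $\Oo[s]_{(\pi)}$, and put $\Psi_i=\partial\Psi/\partial Y_i$.

We claim that $\Psi,\Psi_1,\dots,\Psi_{t+1}$ generate an ideal of $\Oo_1\langle Y_1,\dots,Y_{t+1}\rangle$ that contains a power $\pi^{C_2}$. Otherwise they have a common zero in a finite extension of $\Oo_1[1/\pi]$. This field has characteristic zero, so the derivations $\partial/\partial Y_i$, for $i\geq t+2$, extend to it. Applying them to the equation $\Psi=0$ shows that all the $\Psi_i$ vanish at this zero. That contradicts the smoothness of $\A[1/\pi]$. There are only finitely many choices of $s$, so $C_2$ is a constant.

The ring $\B=(\A/\mathfrak a)_{\mathfrak p}$ is finite over $\Oo_1/\pi^T$. It is flat, and hence free, because the reductions of $\Psi,\Phi_1,\dots,\Phi_t$ form a regular sequence at $\mathfrak p$. By B\'ezout's theorem its rank $n$ satisfies $1\leq n\leq NB^t$.

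Put $\kappa=q^{C_1+\lfloor\log_qT\rfloor}$. Given $i\leq t+1$, choose $i'\leq t+1$ different from $i$. Then $\delta=\Psi_i\,\partial/\partial Y_{i'}-\Psi_{i'}\,\partial/\partial Y_i$ is a derivation of $\A$ that kills $s$. By Lemma \ref{derivations}, $\kappa\delta$ induces an $\Oo_1$-linear derivation of $\B$. For $b\in\B$, the commutator of $b\kappa\delta$ with multiplication by $Y_{i'}$ is multiplication by $\kappa b\Psi_i$. So this element has trace zero. By the claim, $\kappa\pi^{C_2}$ has trace zero too, that is, $\pi^T$ divides $\kappa\pi^{C_2}n$. Thus $T$ is at most a constant times $\log B+\log T$, and the lemma follows.
\end{proof}

\begin{theorem}\label{gap}
Let $q\geq p_0(r)$, and let $W\leq\F_{q^r}^\times$ satisfy $W\F_q^\times=\F_{q^r}^\times$ and $|W\cap\F_q^\times|>r$. There are an integer $K$ prime to $q$ and a number $c>0$ with the following property. Suppose that $\F_{q^r}\rtimes W$ acts freely and cohomologically trivially on an $r$-sphere product, and that $K$ divides every $a_i$. Then $a_2\geq\exp(c\,a_1)$.
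\end{theorem}

\begin{proof}
Take $K=(q^r-1)\ell$, where $\ell>6rNq$ is a prime so large that the estimates below hold for $a_1\geq\ell$. Put $T=\lfloor a_1/4r\rfloor$. By Proposition \ref{linear}, $a_2-a_1\geq2T$. The elements $\widetilde F_i=\pi^{-a_i}F_i$ of $\A$ reduce to $f_i(Y)$. By Lemma \ref{lift},
\begin{equation}\label{stable}
\gamma\widetilde F_i\in\sum_k\pi^{\max(0,\,a_k-a_i)}\widetilde F_k\A\qquad(\gamma\in\Gamma_0).
\end{equation}

We first show that $\widetilde F_1\in\pi^T\A$. Otherwise $\widetilde F_1=\pi^n\Phi$, where $n<T$ and $\Phi$ has nonzero reduction $\overline\Phi$. By \eqref{stable}, the ideal $(\Phi,\pi^T)$ is $\Gamma_0$-stable.

Say that a series has \emph{type $b$} if it can be written as $\sum_i\pi^i\varphi_i(Y)$ with $\deg\varphi_i\leq b+i$. Then $\widetilde F_1$ has type $a_1$ and $\Psi$ has type $N$. Suppose that a series of type $b$ is divisible by $\pi$ in $\A$. Subtracting a multiple of $\Psi$ by a polynomial of degree at most $b-N$, and dividing by $\pi$, gives a series of type $b+1$. Hence $\deg\overline\Phi\leq a_1+n\leq2a_1$.

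Since $F_1$ is $W$-invariant, $\overline\Phi$ is nonzero on every rational hyperplane. If it is not constant on one of them, then Lemma \ref{trace} applies with $t=1$. It gives $T\leq C\log2a_1$, which is false for large $a_1$. So $\overline\Phi$ is constant on each hyperplane. The hyperplanes share the origin, so $\overline\Phi$ is a nonzero constant and $\Phi$ is a unit.

Now $\pi^{-N}\Psi(\pi Y')$ reduces to a nonzero multiple of $L(Y')$ minus $1$. So $\A$ has a point, in a finite extension of $\Oo$, at which $\pi$ divides every $Y_i$. At this point $\pi^{a_1}$ divides $\widetilde F_1$, which contradicts $n<T$. This proves that $\widetilde F_1\in\pi^T\A$. In particular $L$ divides $f_1$.

Let $j\geq2$ be least such that $j=r$ or $a_{j+1}-a_j\geq a_1$. Then $a_j\leq ra_2$. By \eqref{stable} and what we have just proved, the ideal $(\widetilde F_2,\dots,\widetilde F_j,\pi^T)$ is $\Gamma_0$-stable. Since $L$ divides $f_1$, the common zero set of $L,f_2,\dots,f_j$ has dimension $r-j$. Lemma \ref{trace}, with $t=j-1$, gives $T\leq C\log(ra_2)$. The theorem follows.
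\end{proof}

\section{Fixed points of approximate spheres}\label{s:fixed}

In this section $p$ is an odd prime. The obstruction of \cite{Un,OY} comes from the homotopy fixed points of the centre of a Sylow $p$-subgroup on a sphere. Our space is a sphere only through a range of dimensions. We therefore truncate the cosimplicial resolution used in the proofs of the Sullivan conjecture \cite{La,DMN}, and keep track of what is lost.

Let $Z$ be an elementary abelian $p$-group, and put $H=H^*(Z)$. Write $H_Z^*$ for Borel cohomology. We use Lannes' functor $\Fix$, the left adjoint of $H\otimes-$ from unstable modules to unstable $H$-modules \cite{La}. It is exact. The natural map $\Fix H_Z^*(Y)\to H^*(Y^Z)$ is an isomorphism if $Y$ is a finite $Z$-complex. It is also an isomorphism if $Y=\Map(EZ,J)$, where $J$ is a simplicial $\F_p$-vector space with finite total homotopy and trivial action.

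Consider unstable algebras $\Lambda$ of finite type with maps $H\to\Lambda\to H$ whose composite is the identity. Let $\overline\Lambda$ be the kernel of the second map. For a graded vector space $M$, let $F(M)$ and $G(M)$ be the free unstable module and the free unstable algebra on $M$. For a bound $B$, define a comonad by
$$\G\Lambda=H\otimes G(\overline\Lambda^{\leq B}).$$
The simplicial object $\G^{\bullet+1}\Lambda$ depends only on $\Lambda$ in degrees at most $B$.

\begin{lemma}\label{resolution}
Let $\Lambda_0=H_Z^*(Y_0)$, where $Y_0$ is the one-point compactification of a real representation of odd dimension $n$. Suppose that $B\geq np^s$, where $s\geq1$. Let $\Theta$ be the identity functor or $\Fix$. Then the homology of $\Theta\G^{\bullet+1}\Lambda_0$ is $\Theta\Lambda_0$ in degree $0$, and vanishes in the degrees $0<j<s$.
\end{lemma}

\begin{proof}
In the category of unstable modules we have
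\begin{equation}\label{ext}
\Ext^j(\Sigma^n\F_p,\Sigma^t\F_p)=0\qquad\text{for }t>np^j
\end{equation}
and all $j,n\geq0$. This is clear if $j=0$ or $n=0$. In general, the loop functor \cite[\S1.7]{Sch} gives an exact sequence in which the group \eqref{ext} lies between $\Ext^j(\Sigma^{n-1}\F_p,\Sigma^{t-1}\F_p)$ and $\Ext^{j-1}(\Sigma^{n'-1}\F_p,\Sigma^{t-1}\F_p)$. Here $n'=pn$ for even $n$, and $n'=p(n-1)+2$ for odd $n$. Since $n'\leq pn$, both groups vanish by induction on $j$ and $n$.

The module $\overline\Lambda_0$ is free of rank one over $H$. Take a minimal resolution of it by unstable $H$-modules $H\otimes F(M_j)$. The resolution splits over $H$, so modulo $H^{>0}$ it becomes a minimal resolution of $\Sigma^n\F_p$. By \eqref{ext}, $M_j$ lies in degrees at most $np^j$.

Apply the Dold--Kan construction, and then replace each term $H\otimes F(M)$ by $H\otimes G(M)$. This gives an augmented simplicial algebra $P_\bullet\to\Lambda_0$. Modulo $H^{>0}$ it is obtained by applying the enveloping algebra functor to a simplicial resolution of $\Sigma^n\F_p$, because $n$ is odd. That functor has a natural filtration whose quotients depend only on the underlying vector space, so it preserves weak equivalences. All terms are free over $H$. Hence $P_\bullet$ is a resolution of $\Lambda_0$.

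We finish with the comparison argument of Barr and Beck \cite{BB}. Let $\mathcal P$ be the category of algebras $H\otimes G(M)$ with $M$ finite-dimensional and in degrees at most $B$. Both $\Z[\Hom(-,P_\bullet)]$ and $\Z[\Hom(-,\G^{\bullet+1}\Lambda_0)]$ resolve the functor $\Z[\Hom(-,\Lambda_0)]$ on $\mathcal P$. Both are representable, and hence projective, in degrees at most $s$. Tensoring with $\Theta$ over $\mathcal P$ shows that $\Theta P_\bullet$ and $\Theta\G^{\bullet+1}\Lambda_0$ have the same homology in degrees below $s$. Since $\Theta$ is exact, the lemma follows.
\end{proof}

\begin{lemma}\label{tower}
Let $P$ be a finite group, and let $E$ be a finite connected free $P$-complex of dimension $\rho\geq1$. Let $T_1\leftarrow\dots\leftarrow T_{2\rho+2}$ be bounded below spectra with $P$-action. Let $I_j$ be the image of $H^*(T_{j-1})\to H^*(T_j)$, and let $u\in H^\nu(T_1)$ be invariant.
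\begin{enumerate}[\rm(a)]
\item If every $I_j$ vanishes below degree $\nu$, then the image of $u$ in $H^\nu(T_{\rho+1})$ extends to a class $U\in H^\nu(E_+\wedge_PT_{\rho+1})$.
\item If every $I_j$ is spanned by the image of $u$, then for any such $U$ the image of $H^*(E_+\wedge_PT_{\rho+1})$ in $H^*(E_+\wedge_PT_{2\rho+2})$ lies in $H^*(E/P)\,U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the spectral sequences with $E_2$-terms $H^*(E/P;H^*(T_j))$. For (a), suppose that $u$ survives to the $i$-th page for $T_{i-1}$. Then $d_iu$ lies in a row below $\nu$, so it maps to zero for $T_i$. Thus $u$ survives to the next page for $T_i$. There are no differentials after $d_\rho$.

For (b), take a class of filtration at least $i$ for $T_j$. Its image for $T_{j+1}$ has leading term $bu$, for some $b\in H^i(E/P)$. Subtracting $bU$ raises the filtration. After $\rho+1$ steps nothing is left.
\end{proof}

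\begin{theorem}\label{upper}
Let $r=2m$, and let $p\geq p_0(r)$ be a prime with $p>3r+1$. Suppose that $\PSL_3(p^m)$ acts freely on an $r$-sphere product $X$. Then $(p-1)/\gcd(3,p-1)$ divides every $a_i$, and
$$2a_2+1\leq(2a_1+1)\,p^{4pd+4},\qquad\text{where }d=\frac{a_1}{p^m+1}.$$
\end{theorem}

\begin{proof}
Let $S$ be the group of upper unitriangular matrices, $Z$ its centre, and $\overline S=S/Z=\F_{p^m}^2$. The preimage $V_c$ of each $\F_{p^m}$-line $c\subset\overline S$ is elementary abelian of rank $r$. One of these subgroups, $V$, is the unipotent radical of a parabolic subgroup. Its normalizer induces on it $\SL_2(p^m)$ and the scalars that are cubes in $\F_p^\times$. The action on cohomology is trivial, so Corollary \ref{sparse} gives the first assertion.

Put $a=a_1$, $n=2a+1$, $\rho=2pd+1$, $s=2\rho+2$ and $B=np^s$. Suppose, for a contradiction, that $2a_2+1>B$. In particular $a_2>pa$.

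\emph{Step 1: the Euler class.} Let $Y$ be the join $S^1*X$, where $S$ acts trivially on $S^1$ and the base point lies in $S^1$. In degrees at most $B$, the reduced Borel cohomology of $Y$ is free on a Thom class $U_Y$ of degree $n$. On $S^1$ this class restricts to the suspension of the transgression $f\in H^{2a}(S)$ of the lowest class of $X$. The total Steenrod power satisfies $P(U_Y)=wU_Y$ for some $w\in H^*(S)$, and so $P(f)=wf$.

By Theorem \ref{koszul}, the polynomial part $f_c$ of $f|_{V_c}$ is nonzero. By Lemma \ref{serre} it is a product of linear forms. On $V$, the class $f$ is polynomial by Corollary \ref{sparse}. It is invariant under $\SL_2(p^m)$, which is transitive on the hyperplanes of $V$. So all hyperplanes occur in $f|_V$ with the same multiplicity, and exactly $a/(p^m+1)=d$ of its linear factors vanish on $Z$. In particular $d$ is a positive integer.

The polynomial part of $w|_{V_c}$ is $\prod(1+\lambda^{p-1})$, where $\lambda$ runs over the linear factors of $f_c$. Restrict to $Z$ and compare degrees. We find that, for every $c$, exactly $d$ factors of $f_c$ vanish on $Z$. Write $V_c=Z\times C$. Then:
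\begin{equation}\label{component}
\text{the part of $f_c$ in }H^{2a-2d}(Z)\otimes H^{2d}(C)\text{ is nonzero.}
\end{equation}

The class $f|_V$ is, up to a scalar, the Euler class of a complex representation of $V$. It is not a zero divisor, so it determines the Steenrod operations on $U_Y|_V$. Let $Y_0$ be the suspension of the one-point compactification of this representation, restricted to $Z$, and put $\Lambda_0=H_Z^*(Y_0)$. Then $H_Z^*(Y)$ agrees with $\Lambda_0$ in degrees at most $B$, and $Y_0^Z=S^{2d+1}$.

\emph{Step 2: two towers.} We work with simplicial sets. For a pointed $S$-space $Y'$, let $J(Y')$ be the $B$-th Postnikov truncation of the reduced simplicial $\F_p$-vector space on $ES_+\wedge_ZY'$. The functor $J$, with values in $B$-truncated simplicial $\F_p\overline S$-modules, has right adjoint $\Map(ES,-)$. The resulting monad gives a cosimplicial pointed $S$-space $Y^\bullet$ under $Y$. Its fixed points $A^\bullet=(Y^\bullet)^Z$ form a cosimplicial pointed $\overline S$-space under $S^1$.

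The cohomology of a product of Eilenberg--Mac\,Lane spaces of type $\F_p$ is a free unstable algebra. Hence
$$H_Z^*(Y^\bullet)=\G^{\bullet+1}H_Z^*(Y)=\G^{\bullet+1}\Lambda_0,\qquad H^*(A^\bullet)=\Fix\G^{\bullet+1}\Lambda_0.$$
Define towers of spectra with $\overline S$-action by
$$T_j=\Tot_j\Sigma^\infty A^\bullet,\qquad T_j'=\Tot_j\Sigma^\infty(ES_+\wedge_ZY^\bullet).$$

The cohomology of $\Tot_j$ is filtered by the images of the cohomology of the $\Tot_i$ with $i\leq j$. For $i<j$, the $i$-th quotient of this filtration is a subquotient of the $i$-th homology of the simplicial cohomology group. Now apply Lemma \ref{resolution}. For $2\leq j\leq s$, the image of $H^*(T_{j-1})\to H^*(T_j)$ is a quotient of $\widetilde H^*(S^{2d+1})$. Likewise the image of $H^*(T'_{j-1})\to H^*(T'_j)$ is a quotient of $\overline\Lambda_0$. The lowest classes, of degrees $2d+1$ and $n$, are invariant because $\overline S$ is a $p$-group.

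Let $E$ be the $\rho$-skeleton of a contractible free $\overline S$-complex of finite type. Lemma \ref{tower}(a) extends the two lowest classes to
$$U\in H^{2d+1}(E_+\wedge_{\overline S}T_{\rho+1}),\qquad U'\in H^n(E_+\wedge_{\overline S}T'_{\rho+1}).$$

\emph{Step 3: the Euler class of the fixed points.} The pullback of $U$ to $S^1$ is the suspension of a class $f'\in H^{2d}(E/\overline S)=H^{2d}(\overline S)$. By Lemma \ref{tower}(b), each $P^iU$ becomes a multiple of $U$ for $T_{2\rho+2}$. So $P^if'$ is a multiple of $f'$ in $H^*(E/\overline S)$. Since $\rho>2pd$, the same holds in $H^*(\overline S)$. By Lemma \ref{serre}, the polynomial part of $f'$ is zero or a product of $d\geq1$ linear forms. Every $\F_p$-hyperplane of $\F_{p^m}^2$ contains an $\F_{p^m}$-line. So the polynomial part of $f'$ vanishes on some line $c$.

\emph{Step 4: comparison with $f$.} Write $V_c=Z\times C$, and identify $C$ with $c\leq\overline S$. The pullback of $U'$ to $E_+\wedge_{\overline S}(ES_+\wedge_ZY)$ is the pullback of $U_Y$, since a class in this lowest degree is determined by its restriction to the fibre. So the pullback of $U'$ to $S^1$ is the suspension of the image of $f$.

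The inclusion $A^\bullet\subseteq Y^\bullet$ gives equivariant maps $(ES/Z)_+\wedge T_j\to T_j'$, compatible with the maps from $S^1$. As a $C$-space, $ES/Z$ is equivalent to $BZ$ with trivial action. Thus $U'$ gives a class in $H\otimes H^*(E_+\wedge_CT_{\rho+1})$. Apply Lemma \ref{tower}(b) to the group $C$, and pull back to $S^1$. We find that the image of $f$ in $H\otimes H^*(E/C)$ is a multiple of $1\otimes f'|_C$.

The map $H^{2d}(C)\to H^{2d}(E/C)$ is injective. So the part of $f|_{V_c}$ in $H^{2a-2d}(Z)\otimes H^{2d}(C)$ has the form $b\otimes f'|_C$. By Step 3 its polynomial part is zero. This contradicts \eqref{component}.
\end{proof}

\appendix

\section{Sullivan models at large primes}

We prove Theorem \ref{koszul}. The argument adapts Halperin's passage to a pure model in rational homotopy theory \cite{Hal}. Hanke \cite{Han} carried that method to primes large compared with the dimension, using tame homotopy theory. Here we bound the number of factors in a product instead of the dimension.

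Fix a bound $w_0$. A \emph{filtered object} of the derived $\infty$-category of $\F_p$ or of $\F_pV$ is a sequence $F_0\to F_1\to\dots\to F_{w_0}$. Filtered objects form a symmetric monoidal $\infty$-category under Day convolution, and a \emph{filtered algebra} is an $E_\infty$-algebra in it. Bifiltered algebras are defined in the same way. An ordinary algebra is regarded as a constant filtered one.

Given a filtered algebra $B$ and a class $z\in H^{n+1}(F_wB)$ with $w\geq1$, we can attach a cell $v$ of degree $n$ and weight $w$ that kills $z$. Over $\F_pV$, ``class'' means a map from a shift of the trivial module. If $p>w_0$, only symmetric groups of order prime to $p$ intervene. So, as in characteristic zero, the new algebra is built from copies of $B$ indexed by the monomials in $v$, with $v^2=0$ if $n$ is odd. A map $B\to B'$ extends over $v$ exactly when it kills $z$. An extension can be altered by any element of $H^n(F_wB')$.

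Put $C=C^*(BV;\F_p)$. Given a bound $\nu_0$, let $C^\flat$ be the filtered algebra with $F_0=\F_p$ and $F_\nu=C$ for $1\leq\nu\leq\nu_0$. The next lemma uses weights to obtain partial formality, in the manner of \cite{CH}.

\begin{lemma}\label{formal}
If $p>(r+2)\nu_0$, there is a map of filtered algebras $C^\flat\to R$ that sends each cohomology class to its polynomial part. Its composite with $R\to\F_p$ is homotopic to restriction to a point.
\end{lemma}

\begin{proof}
We work equivariantly for the scalars $\F_p^\times$ acting on $V$. Suppose that a class of cohomological degree $n$ transforms by the $i$-th power of the character of $y_1$. Define its \emph{defect} to be $2i-n\in\Z/2(p-1)$. The defects in $H^*(V)$ lie in $[0,r]$, and $R$ is the part of defect $0$.

Build $C^\flat$ from cells, by induction on the weight. In weight $1$, take free generators for a basis of $H^{>0}(V)$. In weight $\nu\geq2$, the algebra built so far has $F_{\nu-1}\simeq C$. The new cells kill the cohomology of $F_\nu/F_{\nu-1}$, which is built from products of at least two earlier cells. By induction, they have positive degree and defect in $[1,(r+2)\nu-1]$. By the hypothesis on $p$, the defects of monomials may be treated as nonnegative integers.

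Send the cells of weight $1$ to their polynomial parts. The obstruction to extending over a later cell vanishes unless its attaching class has defect $0$. Such a class is a polynomial in the cells of weight $1$ and defect $0$, and it maps to zero in $H^*(V)$. So it maps to zero in $R$ as well. Finally, all cells have positive degree, so any two maps $C^\flat\to\F_p$ are homotopic.
\end{proof}

Let $x_1,\dots,x_r$ be the standard generators of $H^*(X)$. Choose positive integers $w_i$ such that $\sum c_iw_i$ and $\sum c_in_i$ have the same sign, or are both zero, whenever all $|c_i|\leq2$. There are finitely many sign patterns, so the $w_i$ can be bounded in terms of $r$. Put $w_0=2\sum w_i$.

\begin{lemma}\label{cells}
Suppose that $p>\max(w_0,2^r+1)$. There is a filtered algebra $B$ over $\F_pV$, with a map to $C^*(X)$, such that $F_{w_0}B\simeq C^*(X)$. It has a cell $x_i$ of degree $n_i$ and weight $w_i$ for each $i$, and a cell $x_i'$ of degree $2n_i-1$ and weight $2w_i$ for each even $n_i$. After forgetting the action, $x_i$ is attached trivially and $x_i'$ is attached along $x_i^2$.
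\end{lemma}

\begin{proof}
Attach the cells in order of weight. Suppose that all cells of weight less than $w$ are attached. Let $n$ be the common degree of the generators $x_i$ and the even squares $x_i^2$ of weight $w$.

The cohomology of $F_wB$ has a basis consisting of the square-free monomials of weight at most $w$ in the attached $x_i$, together with those squares. It has trivial $V$-action. By the choice of weights, all of it lies in degrees at most $n$, and it contains every square-free monomial of degree less than $n$.

So the cofibre of $F_wB\to C^*(X)$ has no cohomology below degree $n-1$. In degree $n-1$ it has the trivial module spanned by the squares. Invariant classes in the lowest degree are represented by maps from a shift of the trivial module. We use these maps to attach the cells $x_i'$ of weight $w$. The cofibre then begins in degree $n$, with the trivial module spanned by the $x_i$ of weight $w$, and we attach these in the same way. At the end, $F_{w_0}B$ has the square-free monomials as a basis of its cohomology.
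\end{proof}

\begin{proof}[Proof of Theorem \ref{koszul}]
Taking homotopy fixed points is symmetric monoidal on the thick subcategory generated by the trivial module. So we may regard $B$ as a filtered cell algebra over $C$, with $F_{w_0}B\simeq C^*(X/V)$. List its cells as $v_1,\dots,v_k$ in order of attachment, where $k\leq2r$. Let $B_i$ be the algebra on the first $i$ cells. Put
$$\nu_1=1,\qquad\nu_{i+1}=1+w_0\nu_i,\qquad\nu_0=2\nu_{k+1}.$$
These numbers are bounded in terms of $r$. We take $p_0(r)$ large enough for the two lemmas to apply, and larger than $w_0+\nu_0$.

\emph{Step 1: descent to $C^\flat$.} We construct bifiltered algebras $\B_i$ over $C^\flat$, with maps $\B_i\to B_i$, in which $v_i$ has second weight $\nu_i$. A monomial in $v_1,\dots,v_i$ of first weight at most $w_0$ has second weight less than $\nu_{i+1}$. Hence $F_{w,\nu}\B_i\to F_wB_i$ is an equivalence for $\nu\geq\nu_{i+1}$: both sides are built from one copy of $C$ for each monomial of first weight at most $w$. So the attaching class of $v_{i+1}$ lifts, and this defines $\B_{i+1}$.

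\emph{Step 2: a pure quotient.} We construct graded commutative $R$-algebras $P_i$, concentrated in even degrees, and maps $\B_i\to P_i$. We start with $P_0=R$ and the map of Lemma \ref{formal}. If $v_i$ has even degree, its attaching class maps to zero in $P_{i-1}$. Choose an extension over $v_i$, put $P_i=P_{i-1}[t_i]$, and alter the extension by the new variable $t_i$. If $v_i$ has odd degree, let $g_i\in P_{i-1}$ be the image of its attaching class, put $P_i=P_{i-1}/(g_i)$, and extend.

Suppose that $b$ of the spheres have even dimension. Then $P=P_k$ is the quotient of a polynomial ring in $r+b$ variables by $r$ homogeneous equations, all variables and equations having positive degree.

The algebra $P$ is finite-dimensional. Indeed, elements of $R$ of large degree vanish in $H^*(X/V)=H^*(F_{w_0,\nu_0}\B_k)$, and so they vanish in $P$. Moreover the map $\B_k\to P/R^{>0}P$ factors through $\B_k\otimes_{C^\flat}\F_p$. In this last algebra each even generator of $H^*(X)$ gives a class of square zero, by Lemma \ref{cells}. That class maps to the corresponding variable $t_i$ plus a polynomial in the earlier variables. So all the $t_i$ are nilpotent in $P/R^{>0}P$.

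By Krull's height theorem, $b=0$. Thus all the spheres have odd dimension, $k=r$, and $g_1,\dots,g_r$ lift to a regular sequence in $R$.

\emph{Step 3: the orbit space.} All cells are now odd, so the filtration of each $B_i$ is constant from weight $w_1+\dots+w_r$ on. Let $A_i$ be its stable value. Then $A_i$ is the cofibre of multiplication by the attaching class of $x_i$ on $A_{i-1}$.

Suppose inductively that $H^*(A_{i-1})=H^*(V)/(f_1,\dots,f_{i-1})$, and that the polynomial parts of $f_1,\dots,f_{i-1}$ generate the kernel of $R\to P_{i-1}$. The attaching class is then represented by some $f_i\in H^{n_i+1}(V)$, whose polynomial part maps to $g_i$. Filtering $H^*(V)$ by powers of its nilradical shows that $f_1,\dots,f_i$ is a regular sequence on $H^*(V)$. Hence $H^*(A_i)=H^*(V)/(f_1,\dots,f_i)$. Since $A_r\simeq C^*(X/V)$, the theorem follows.
\end{proof}

\end{document}
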